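\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title[Failure of soliton resolution on star graphs]{Recurrent collisions and failure of soliton resolution on star graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing cubic nonlinear Schr\"odinger (NLS) equation on a star graph with weighted Kirchhoff conditions. We assume that every edge carries less than half of the total weight, as on the standard Kirchhoff graph with three or more edges. We prove that soliton resolution fails for this equation. For every sufficiently lacunary sequence of times, there is a solution with initial datum in $H^1\cap L^1$ whose solitons collide at the vertex at these times. Between the collisions, the solitons travel along the edges to distances that tend to infinity. The limiting profile at the collisions is the double-pole solution, which is not a bound state. The returns are caused by small pulses of radiation. At the vertex, a pulse changes the binding energy of the solitons at third order in its amplitude, whereas on the line this energy is conserved.
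\end{abstract}

\maketitle

\section{Introduction}

{\em The soliton resolution conjecture} predicts that a global solution of a dispersive equation eventually splits into bound states that move apart and radiation that decays \cite{Soffer,Tao}. To prove such a statement for all large times, one has to exclude that solitons which have separated come back and collide again, infinitely often. For the radial energy-critical wave equation, this is a central step of the proof \cite{JL}.

For the cubic NLS equation on the line, solitons and breathers correspond to the eigenvalues of the Zakharov--Shabat operator \cite{ZS}. These are conserved, so radiation cannot change the period of a breather. Resolution is proved in \cite{BJM} for generic localized data. It is proved in \cite{CP,Saal} near solitons and multi-solitons for perturbations with $\jb{x}^su\in L^2$, $s>\frac12$, and in \cite{DP} near a soliton for even data in the presence of a delta potential.

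Less is known about the dynamics on {\em star graphs}, see the review \cite{Noja}. Fast solitons split at the vertex \cite{ACFN}, slow solitons are reflected \cite{CN}, and small solutions undergo modified scattering \cite{AIMMU}. The half-soliton state is nonlinearly unstable \cite{KP1}. On {\em balanced star graphs} \cite{Sob} with one incoming edge, the momentum is monotone in time \cite{KP2}. Kairzhan, Pelinovsky and Goodman \cite{KPG} used this to study the irreversible drift of shifted states towards the vertex. In their simulations, the state eventually breaks up into waves that leave the vertex. These results suggest that every solution settles down to a bound state at the vertex, escaping solitons, and radiation.

We show that {\em this is false on every star graph without a dominant edge}, and in particular on the standard Y-junction. We construct solutions with one soliton on each edge such that the solitons go arbitrarily far from the vertex and return to it infinitely many times. The collision times can be prescribed. Such solutions are analogues of the oscillatory motions in the three-body problem \cite{Moser}.

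The closest results known to us are the recent counterexamples to resolution into fixed profiles for energy-critical equations. They are due to Chen, Holmer and Shen \cite{CHS1,CHS2} for the wave equation and to Chung and Han \cite{CH} for the NLS equation. There, weak radiation drives a single core along a family of stationary states, and the core stays close to this family. Our solutions are also driven by weak radiation. However, the equation is subcritical, the data are integrable, and a profile that is not a bound state reappears at arbitrarily late times.

The mechanism is as follows. A breather with a long period $T$ consists of solitons that are bound with an energy of order $T^{-2}$. We let a pulse of amplitude $\eps$ reach the vertex at the time of a collision. Integrability on the edges forces the binding energy to be unchanged at order $\eps^2$. At order $\eps^3$, the vertex produces a resonance between the waves of the pulse, and the binding energy changes. A pulse with $\eps=T^{-2/3}$ therefore turns a breather of period $T$ into one of much longer period. At order $\eps^2$, the pulse also breaks the symmetry between the edges. This effect can be cancelled when no edge is dominant. As in \cite{MM,CMM}, we solve the equation backward in time, fix the free parameters by a topological argument, and pass to a limit.

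Section \ref{sec-main} states the main results. Section \ref{sec-linear} describes the two-soliton family and the linear estimates. Section \ref{sec-pulses} constructs the radiation. Section \ref{sec-stage} follows the solution through one collision and one excursion. Section \ref{sec-proof} completes the proof, and Section \ref{sec-conclusion} lists open problems.

\section{Main results}
\label{sec-main}

Let $\Gamma$ consist of $N$ half-lines joined at one vertex, each parameterized by $\R^+$. Fix weights $w_j>0$ with $\sum_jw_j=1$ and define
\[
H^1_\Gamma=\{u\in H^1(\Gamma): u_1(0)=\dots=u_N(0)\},\quad
H^2_\Gamma=\Big\{u\in H^2(\Gamma)\cap H^1_\Gamma:\sum_jw_ju_j'(0)=0\Big\}.
\]
We study the NLS equation
\begin{equation}\label{nls}
iu_t+\Delta u+f(u)=0,\qquad f(u)=2|u|^2u,
\end{equation}
where $\Delta$ has the domain $H^2_\Gamma$ and $f$ acts componentwise. This is the equation of \cite{KPG} in the variables $u_j=\alpha_j\psi_j$, with $w_j$ proportional to $\alpha_j^{-2}$. We use the real inner product and the symplectic form
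\[
\jb{u,v}=\sum_jw_j\re\int_0^\infty u_j\bar v_j\,dx,\qquad \omega(u,v)=\jb{iu,v}.
\]
The same notation, without weights, is used on the line. Equation \eqref{nls} is globally well-posed in $H^1_\Gamma$, and it conserves the mass $\|u\|_2^2$ and the energy $\|u'\|_2^2-\|u\|_4^4$ \cite{ACFN,KP2}.

We assume that {\em no edge is dominant}:
\begin{equation}\label{weights}
w_j<\tfrac12,\qquad j=1,\dots,N.
\end{equation}
This holds for the standard Kirchhoff graph, $w_j=1/N$, whenever $N\ge3$. It also holds for every balanced star graph with at least two incoming and two outgoing edges.

An even solution of the NLS equation on the line, placed on every edge, solves \eqref{nls}. For $0\le\delta\le\frac14$ we use the even solutions
\begin{equation}\label{breather}
B_\delta(x,t)=2e^{i(1+\delta^2)t}\,\frac{e^{-x}(\beta+\alpha)+e^{x}(\bar\beta-\bar\alpha)}{\cosh2x+|\beta|^2+(2-\delta^2)|\alpha|^2},
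\end{equation}
where $\alpha=\delta^{-1}\sinh\delta(x+2it)$ and $\beta=\cosh\delta(x+2it)$. For $\delta>0$ this is a {\em breather}: with $T=\pi/(2\delta)$, we have $B_\delta(t+T)=-e^{i(1+\delta^2)T}B_\delta(t)$. The limit $\delta=0$ is the {\em double-pole solution} \cite{ZS,Olm},
\[
B_0(x,t)=2e^{it}\,\frac{(1+2it)\cosh x-x\sinh x}{\cosh^2x+x^2+4t^2}.
\]
Its solitons collide once, at $t=0$, and then escape along the edges like $\log t$. In particular, its orbit is not precompact.

The following theorem is our main result.

\begin{theorem}\label{main}
Assume \eqref{weights}. There exists $T_*>0$ with the following property. Let $0=t_0<t_1<t_2<\dots$ be any sequence whose gaps $T_n=t_n-t_{n-1}$ satisfy
\[
T_1\ge T_*,\qquad T_{n+1}\ge T_n^{100},
\]
and let $\delta_n=\pi/(2T_n)$. Then there are phases $\vartheta_n$ and a solution $u\in C(\R,H^1_\Gamma)$ of \eqref{nls} such that $\jb{x}^{11/20}u(0)\in L^2(\Gamma)$ and
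\begin{equation}\label{shadow}
\lim_{n\to\infty}\ \sup_{t_{n-1}\le t\le t_n}\big\|u(t)-e^{i\vartheta_{n-1}}B_{\delta_n}(t-t_{n-1})\big\|_{L^\infty(\Gamma)}=0.
\end{equation}
Moreover, $\|u(t_1)-B_0(0)\|_{H^1(\Gamma)}$ is arbitrarily small if $T_1$ is large enough.
\end{theorem}

By \eqref{shadow}, the solution alternates between two configurations. Up to phase factors and errors that vanish in $L^\infty$, we have on every edge
\begin{equation}\label{two}
u_j(t_n)\approx B_0(0),\qquad u_j\big(t_n-\tfrac12T_n\big)\approx\sech\big(x-\log(4T_n/\pi)\big).
\end{equation}

Suppose that a solution is asymptotically the sum of escaping solitons, radiation, and a bound state at the vertex. The bound state may be a standing wave, a breather, or any other solution with a precompact orbit. Then the solution is attracted, on bounded parts of $\Gamma$, by a compact invariant set. Even this weak form of resolution fails.

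\begin{corollary}\label{cor}
Let $u$ be as in Theorem \ref{main}. There is no compact set $\mathcal K\subset H^1_\Gamma$, invariant under the flow of \eqref{nls}, such that
\[
\lim_{t\to\infty}\ \inf_{v\in\mathcal K}\|u(t)-v\|_{L^2(\{x<R\})}=0\quad\text{for every }R>0.
\]
Moreover, $\liminf_{t\to\infty}|u(0,t)|=0$ and $\limsup_{t\to\infty}|u(0,t)|=2$ at the vertex.
\end{corollary}

\begin{proof}
By \eqref{two} and compactness, such a set would contain $e^{i\vartheta}B_0(0)$ for some $\vartheta$. The orbit of $B_0$ would then be precompact, which it is not. The last claim follows from \eqref{shadow}, since $|B_\delta(0,t)|\le2=|B_\delta(0,0)|$.
\end{proof}

\begin{remark}
Since $\frac{11}{20}>\frac12$, the datum is integrable, and it has the decay required on the line in \cite{CP,Saal}. The theorem concerns special solutions. It says nothing against resolution for generic data or along a sequence of times.
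\end{remark}

\section{Two-solitons and linear estimates}
\label{sec-linear}

\subsection{The two-soliton family}

On the line, the NLS equation for $q$ is the compatibility condition of
\begin{equation}\label{lax}
\Psi_x=\begin{pmatrix}z/2&q\\-\bar q&-z/2\end{pmatrix}\Psi,\qquad
\Psi_t=i\begin{pmatrix}z^2/2+|q|^2&zq+q_x\\ \bar q_x-z\bar q&-z^2/2-|q|^2\end{pmatrix}\Psi .
\end{equation}
We recall the dressing construction \cite{ZS,FT} in a form that allows the two eigenvalues to merge, cf.\ \cite{KT}. For complex $s$ near $1$ and $E$ near $0$, let
\[
\Pi(z)=(z-s)^2-E,\qquad \nu(z)=e^\gamma\big(\beta+\alpha(z-s)\big),\qquad \beta^2-E\alpha^2=1.
\]
The roots $s_1,s_2$ of $\Pi$ are the eigenvalues, and we call $E$ the {\em binding energy}. The polynomial $\nu$ depends on $(x,t)$ through multiplication by $e^{zx+iz^2t}$ modulo $\Pi$. That is,
\[
(\gamma,\alpha,\beta)_x=(s,\beta,E\alpha),\qquad (\gamma,\alpha,\beta)_t=i(s^2+E,\,2s\beta,\,2sE\alpha).
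\]
There is a unique matrix polynomial $P(z)=z^2I+O(z)$ such that
\[
P(z)=\sigma_2\overline{P(-\bar z)}\sigma_2,\qquad P(z)\,(\nu(z),1)^T\equiv0\pmod\Pi,
\]
where $\sigma_2,\sigma_3$ denote the Pauli matrices. Then $\Psi=Pe^{(zx+iz^2t)\sigma_3/2}$ solves \eqref{lax} with $q=-\lim_{z\to\infty}P_{12}/z$. With $\varsigma=2\re s$, Cramer's rule gives
\begin{equation}\label{q}
\begin{split}
q&=D^{-1}\Big(e^{-\bar\gamma}\big[2\varsigma\beta+(\varsigma^2+2i\im E)\alpha\big]+e^{\gamma}\big[2\varsigma\bar\beta-(\varsigma^2-2i\im E)\bar\alpha\big]\Big),\\
D&=2\cosh(2\re\gamma)+2|\beta|^2+(\varsigma^2-2\re E)|\alpha|^2 .
\end{split}
\end{equation}
We also have the standard identity $|q|^2=\partial_x^2\log D$. The solution $B_\delta$ corresponds to $s=1$, $E=\delta^2$, and $(\gamma,\alpha,\beta)=(0,0,1)$ at $x=t=0$.

Derivatives of $q$ with respect to the parameters are called {\em tangent vectors}. They solve the linearized equation, and at $B_\delta$ they are $O(\jb t^Ce^{-|x|/2})$ with all derivatives. For $v(z)=v_0+v_1(z-s)$, let $\psi_v$ be the tangent vector generated by $\nu\mapsto e^{\lambda v}\nu$, $\lambda\in\R$. The next lemma is a form of the action--angle relations \cite{FT}.

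\begin{lemma}\label{lem-pairing}
Let $\dot q$ be a tangent vector, and let $\dot s$, $\dot E$ be the corresponding variations of $s$, $E$. Then
\begin{equation}\label{pairing}
\omega(\psi_v,\dot q)=-\im(2v_0\dot s+v_1\dot E).
\end{equation}
In particular, the tangent space has real dimension $8$.
\end{lemma}

\begin{proof}
The left side is independent of $t$. By continuity we may assume $\im s_1\ne\im s_2$. As $t\to\infty$, the solution splits into two solitons
\begin{equation}\label{one}
2\re(S)\,\frac{G}{1+|G|^2},\qquad G=e^{Sx+c},
\end{equation}
where $S=s_k$, and $G/\nu(s_k)$ depends only on $s_1,s_2$. For one soliton, the variations $\dot c=i$ and $\dot c=S$ generate $iq$ and $q_x$. The mass is $2\re S$ and the momentum is $2\re S\im S$. Hence the pairing of a variation $\dot c=v$ with any other variation equals $-\im(v\dot S)$. It remains to note that $v(s_1)\dot s_1+v(s_2)\dot s_2=2v_0\dot s+v_1\dot E$.
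\end{proof}

Write $\gamma=i\theta$ and $\alpha=ia$ at $x=0$. By \eqref{q}, the reflection $x\mapsto-x$ acts on $(s,E,\theta,a,\beta)$ by complex conjugation. When the solitons are far apart, we put $a=e^y$, $\mu=\beta/a$ and use the coordinates $p=(s,\theta,y,\mu)\in\mathbb C^4$. We denote the profile by $q(x;p)$, so that $q(-x;p)=q(x;\bar p)$. The flow is
\begin{equation}\label{X}
\dot p=X(p):=\big(0,\ s^2+E,\ 2s\mu,\ -2se^{-2y}\big),\qquad E=e^{-2y}-\mu^2 .
\end{equation}

\begin{lemma}\label{lem-outer}
Let $\tau$ be large, $|s-1|+|\mu|\lesssim\tau^{-1}$, and $|y-\log\tau|+|\im\theta|\lesssim1$. Then every derivative of $q(x;p)$ in $(x,p)$ is
\[
O\big(\jb x^Ce^{-|x-\log\tau|}\big)\ \text{ for }0\le x\le\tau^{1/2},\qquad O(e^{-x/2})\ \text{ for }x\ge\tau^{1/2}.
\]
It differs by $O(\tau^{-1/2})$ in $L^2(\R^+)$ from the same derivative of the soliton \eqref{one} with
\[
S=s+i\mu,\qquad G=\frac{ie^{Sx+i\theta-y}}{2\re s+2i\re\mu}.
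\]
\end{lemma}

\begin{proof}
Let $0\le x\le\tau^{1/2}$. Since $E+\mu^2=O(\tau^{-2})$, we have
\[
e^{-y}\alpha=ie^{-i\mu x}+O(\jb x^C\tau^{-2}),\qquad e^{-y}\beta=\mu e^{-i\mu x}+O(\jb x^C\tau^{-2}),
\]
and these relations can be differentiated. Thus $D$ is comparable to $e^{2x}+\tau^2$, which gives the first bound. If we drop these errors and the terms with $e^{-\bar\gamma}$ and $e^{-2\re\gamma}$, then \eqref{q} becomes the stated soliton. For $x\ge\tau^{1/2}$ we use $D\ge e^{2\re\gamma}$ and $|\alpha|+|\beta|\lesssim\tau\jb xe^{Cx/\tau}$.
\end{proof}

\subsection{Linearization at $B_\delta$}

Let $L=\partial_x^2+f'(B_\delta)$, where $f'$ is the real derivative of $f$. Following Kaup \cite{Kaup}, we solve the equation $i\eta_t+L\eta=0$ by squared eigenfunctions. Define the real-linear operator
\[
A(t)F=\frac1{2\pi}\int_\R\frac{P_{11}(i\xi)^2e^{i\xi x}\hat F(\xi)-P_{12}(i\xi)^2e^{-i\xi x}\overline{\hat F(\xi)}}{|\Pi(i\xi)|^2}\,d\xi .
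\]
On the imaginary axis, $|P_{11}|^2+|P_{12}|^2=\det P=|\Pi|^2$. Hence the coefficients of $P$ are bounded uniformly in $x,t,\delta$, and $A(t)-1$ is a finite sum of bounded functions times rational Fourier multipliers of negative order, some followed by conjugation. In particular, $A(t)$ and its transpose are uniformly bounded on every $L^p(\R)$.

By uniqueness of $P$, the entry $P_{11}$ is even and $P_{12}$ is odd under $(x,z)\mapsto(-x,-z)$. So $A(t)$ commutes with the reflection. By Cramer's rule,
\begin{equation}\label{Plimit}
(P_{11},P_{12})\to(\Pi(\pm z),0)\quad\text{as }x\to\pm\infty,
\end{equation}
and the errors in the coefficients are $O(\jb t^Ce^{-|x|/2})$ with all derivatives. Let $\mathsf m$ be the unitary Fourier multiplier with symbol $\Pi(i\xi)/\Pi(-i\xi)$.

We call a function {\em admissible} if each of its derivatives is $O(\jb x^{C}\jb t^{-K})$ for every $K$, with $C$ depending on $K$ and on the derivative. A free solution $F$, that is, $iF_t+F_{xx}=0$, with $\hat F\in C_c^\infty(\R\setminus\{0\})$ is admissible by non-stationary phase. Then $AF$ is admissible too. By \eqref{Plimit}, $AF-\mathsf mF$ is a Schwartz function of $(x,t)$ for $x\ge0$.

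\begin{lemma}\label{lem-A}
The operator $A(t)$ maps free solutions to solutions of $i\eta_t+L\eta=0$. It preserves $\omega$, and its range in $L^2(\R)$ is the $\omega$-orthogonal complement of the tangent space at $B_\delta(t)$.
\end{lemma}

\begin{proof}
Let $z$ be imaginary and let $H$ be a constant traceless Hermitian matrix. Then $Y=\Psi H\Psi^{-1}$ is Hermitian. A direct calculation from \eqref{lax} gives
\[
(i\partial_t+\partial_x^2)Y_{12}+4|q|^2Y_{12}+2q^2\overline{Y_{12}}=0 .
\]
For off-diagonal $H$, the entry $Y_{12}$ is the integrand of $A$. This proves the first claim.

Let $F$ be a free solution as above, and let $F_\pm$ be its parts with $\pm\xi>0$. By \eqref{Plimit}, $AF-\mathsf mF_+-\mathsf m^{-1}F_-\to0$ in $L^2$ as $t\to\infty$. The form $\omega$ is conserved by the linearized flow. Letting $t\to\infty$, we see that $A$ preserves $\omega$ and that its range is $\omega$-orthogonal to the tangent vectors. In particular, $A$ is injective.

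Up to a compact operator, $A$ is the paired convolution operator $1_{x>0}\mathsf m+1_{x<0}\mathsf m^{-1}$. Such an operator is Fredholm, and its index is, up to sign, the winding number of the ratio of the two symbols \cite{GF}. This number is $\pm4$, so the real index is $\pm8$. Since $A$ is injective, its range is closed and has codimension $8$. Lemma \ref{lem-pairing} completes the proof.
\end{proof}

Let $\R^N_0=\{d\in\R^N:\sum_jw_jd_j=0\}$. On $\Gamma$, we extend the mean $\sum_jw_j\eta_j$ evenly to the line, and we extend the differences between the $\eta_j$ and the mean oddly. This turns the linearized flow on $\Gamma$ into copies of the linearized flow on the line. Let $\mathcal T_t$ be the $4N$-dimensional space spanned by the even tangent vectors, placed on every edge, and by the products $d\psi$ with $d\in\R^N_0$ and $\psi$ an odd tangent vector. By Lemma \ref{lem-A}, there is a symplectic projection $P_d(t)$ onto $\mathcal T_t$, and it commutes with the flow.

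On the range of $P_c=1-P_d$, the propagator is $A(t)e^{i(t-t')\partial_x^2}A(t')^\sharp$, where $A^\sharp$ is the symplectic adjoint of $A$. Put
\[
\mathcal S=L^\infty_tL^2_x\cap L^4_tL^\infty_x,\qquad \mathcal S^*=L^1_tL^2_x+L^{4/3}_tL^1_x.
\]
The Strichartz estimates for the free equation give, uniformly in $\delta$ and $t<t'$,
\begin{equation}\label{strichartz}
\|P_c\eta\|_{\mathcal S[t,t']}\lesssim\|\eta(t')\|_2+\|i\eta_t+L\eta\|_{\mathcal S^*[t,t']}.
\end{equation}

\section{Construction of the radiation}
\label{sec-pulses}

\subsection{Step 1: Choice of the pulses}

In this section $A$ refers to $B_0$. We write
\[
f(B_0+\rho)=f(B_0)+f'(B_0)\rho+f_2(\rho,\rho)+f(\rho),\qquad f_2(g,h)=2(B_0g\bar h+B_0\bar gh+\bar B_0gh).
\]
A {\em pulse} is an odd free solution $F$ with $\hat F\in C_c^\infty(\R\setminus\{0\})$. We associate with it the odd functions
\[
W=AF,\qquad W^\flat=(\partial_t-i)W-A(\partial_t-i)F .
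\]
By \eqref{Plimit}, $W^\flat$ is a Schwartz function of $(x,t)$. We use one even and two odd tangent vectors at $B_0$:
\[
\psi^0=\psi_{2i(z-1)}=(\partial_t-i)B_0,\qquad \psi^1=\psi_z=\partial_xB_0,\qquad \psi^2=\psi_{2-z}.
\]
With $(g,h)=\re\int_\R\int_0^\infty g\bar h\,dx\,dt$, define two real quadratic forms and a real cubic form,
\[
\cQ_i(F)=(f_2(W,W),\psi^i),\quad i=1,2,\qquad \cC(F)=(f(W),\psi^0)+(f_2(W,W),W^\flat).
\]

A {\em pulse on $\Gamma$} is an $N$-tuple $F=(F_j)$ of pulses with $\sum_jw_jF_j=0$. Then $W=(AF_j)$ solves the linearized equation on $\Gamma$. We set $\cC(F)=\sum_jw_j\cC(F_j)$. We denote by $\cQ_i^\circ(F)\in\R^N_0$ the vector $(\cQ_i(F_j))_j$ minus its weighted mean. It will turn out that $\cC$ measures the change of the binding energy, and $\cQ_i^\circ$ the loss of symmetry. The following lemma is the only place where \eqref{weights} is used.

\begin{lemma}\label{lem-pulses}
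There is a smooth family $F(b)$, $b=(b_0,\dots,b_{N-1})\in[-1,1]^N$, in a finite-dimensional space of pulses on $\Gamma$, and a continuous function $c(b)>0$, such that
\[
\cC(F(b))=\frac{\pi^2}4\Big(1+\frac{b_0}2\Big),\qquad \cQ_2^\circ(F(b))=0,\qquad \cQ_1^\circ(F(b))_j=c(b)\,b_j\quad(1\le j<N).
\]
\end{lemma}

\begin{proof}
For $g(t)=\int\hat g(\sigma)e^{-i\sigma t}d\sigma$ with $\hat g\in C_c^\infty$, and for large $k$, consider the packet
\[
F_{k,g}=\int\hat g(\sigma)\sin\big(\sqrt{k^2+\sigma}\,x\big)e^{-i(k^2+\sigma)t}\,d\sigma .
\]
Since $A-1$ has negative order,
\begin{equation}\label{packet}
AF_{k,g}=g(t)\sin(kx)e^{-ik^2t}+k^{-1}\sum_{\pm,\pm}g_{\pm\pm}(x,t)\,e^{\pm ikx\pm ik^2t},
\end{equation}
where the $g_{\pm\pm}$ are admissible uniformly in $k$. The function $W^\flat$ has the same form without the first term. In the forms $\cQ_i$ and $\cC$, every product with a nonzero total time frequency contributes $O(k^{-\infty})$. Therefore
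\[
\cQ_i(F_{k,g})\to2\int|g|^2m_i\,dt\quad\text{as }k\to\infty,\qquad m_i(t)=\re\int_0^\infty B_0\overline{\psi^i}\,dx .
\]
Here $2m_i$ is the variation of the mass on $\R^+$, and this mass equals $2-\partial_x\log D(0)$. Along $\psi_v$ with real $v_0,v_1$, we have
\[
D=2\cosh2(x+\lambda v_0)+2+4(x+\lambda v_1)^2+16t^2 .
\]
It follows that $m_1=-2/(1+4t^2)$ and $m_2=0$.

Define $d^l\in\R^N_0$ by $d^l_j=1-\delta_{jl}/w_l$. By \eqref{weights},
\[
(d^l_j)^2=1+c_l\delta_{jl},\quad c_l=\frac{1-2w_l}{w_l^2}>0,\qquad \Lambda:=\sum_jw_j(d^1_j)^3=-(1-w_1)c_1\ne0 .
\]
Since $\psi^0(0,t)=4ie^{it}(1-2it)^{-2}$ does not vanish, we can fix envelopes $g,h$ with
\[
I:=\re\int g^2\,\bar h\,\overline{\psi^0(0,t)}\,dt\neq0 .
\]

We distinguish two cases. If the form $\cQ_2$ has infinite rank, it is nonzero on every subspace of finite codimension. We can then choose pulses $\varphi_1,\dots,\varphi_N$ that are mutually orthogonal for both $\cQ_1$ and $\cQ_2$ and have a common value $\cQ_2(\varphi_l)=\varrho\in\{1,-1\}$. If $\cQ_2$ has finite rank, we put $\varphi_l=0$ and $\varrho=0$, and we replace every packet below by its projection onto the kernel of $\cQ_2$. This changes the packet by $O(k^{-\infty})$ in a fixed finite-dimensional space.

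For positive parameters $\lambda_l,\lambda_l'$ and $k_l=5^{l/2}k$, let
\[
F^\pm=\sum_{l=1}^Nd^l\Big(\sqrt{\lambda_l}\,\varphi_l+\sqrt{\lambda_l'}\,F_{k_l,g}\Big)+d^1\big(F_{k,g}\pm F_{\sqrt2k,h}\big).
\]
As $k\to\infty$, the pair $(\cQ_1^\circ,\cQ_2^\circ)(F^\pm)$ converges, locally in $C^1$ with respect to $(\lambda,\lambda')$. Up to the subtraction of means, the limit is
\[
\Big(c_l\big(\lambda_l\cQ_1(\varphi_l)-q_0\lambda_l'-q_1\delta_{l1}\big)\Big)_l,\qquad(\varrho\,c_l\lambda_l)_l,
\]
with constants $q_0,q_1>0$. This affine map is onto $\R^N_0\times\R^N_0$ in the first case. In the second case it is onto $\R^N_0\times\{0\}$, and $\cQ_2^\circ(F^\pm)$ vanishes identically. The affine map has a zero with positive coordinates: take $\lambda_l=1/c_l$, and choose the $\lambda_l'$ so that all entries of the first vector equal one large negative number.

Restrict the parameters to an affine subspace through this zero that is complementary to the kernel. For large $k$ and either sign, the implicit function theorem gives a unique nearby zero of $(\cQ_1^\circ,\cQ_2^\circ)(F^\pm)$, and this zero is regular. The maps for the two signs differ by $O(k^{-\infty})$, and so do their zeros.

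We now compare the values of $\cC$ at the two zeros. Among the cubic terms that are odd in $F_{\sqrt2k,h}$, only those that contain $F_{k,g}$ twice can have zero time frequency. Their spatial frequencies $\pm k\pm k\pm\sqrt2k$ do not vanish. We integrate by parts in $x$, using $\int_0^\infty\sin^2(kx)\sin(\sqrt2kx)\,dx=1/(\sqrt2k)$ in the Abel sense. By \eqref{packet},
\[
\cC(F^+)-\cC(F^-)=2\sqrt2\,\Lambda I\,k^{-1}+O(k^{-2}).
\]
So for a fixed large $k$, one of the two regular zeros has $\cC\ne0$. Near this zero, the implicit function theorem gives a family with $\cQ_2^\circ=0$, $\cC\neq0$, and $(\cQ_1^\circ)_j=cb_j$ for $j<N$, with a small constant $c>0$. Finally, we multiply each member by the real number that gives $\cC$ the required value.
\end{proof}

\subsection{Step 2: An exact solution containing all the pulses}

Let
\[
\eps_n=T_n^{-2/3},\qquad \vartheta_1=0,\qquad \vartheta_n=\vartheta_{n-1}+(1+\delta_n^2)T_n+\pi .
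\]
Fix an integer $n_*\ge2$ and parameters $b^1,\dots,b^{n_*}\in[-1,1]^N$, and put $\widetilde F^n=\mathsf mF(b^n)$. From now on, all estimates are uniform in $n$, $n_*$ and these parameters, and $o(1)$ refers to the limit $T_1\to\infty$.

We use the following theorem of Hayashi and Naumkin \cite[Theorem 1.1]{HN}. If $s>\frac12$ is at most $1$ and $\|Z(0)\|_{H^s}+\|\jb x^sZ(0)\|_2=\epsilon$ is small, then the solution of the cubic NLS equation on the line satisfies $\|Z(t)\|_\infty\le C\epsilon\jb t^{-1/2}$.

\begin{lemma}\label{lem-Z}
There are solutions $Z_1,\dots,Z_N$ of the NLS equation on the line, depending continuously in $H^1$ on $(b^n)$, such that $Z=(Z_j)$ satisfies
\begin{equation}\label{Zdecay}
\|\jb x^{3/5}Z(0)\|_2+\sup_t\big(\|Z(t)\|_{H^1}+\jb t^{1/2}\|Z(t)\|_\infty\big)=o(1).
\end{equation}
For every $K$ there is $C$ such that, for $n\le n_*$, $t\ge t_{n-1}$, $x\ge0$ and $l=0,1$,
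\begin{multline}\label{Zlocal}
\big|\partial_x^l\big(Z(x,t)-\eps_ne^{i\vartheta_n}\widetilde F^n(x,t-t_n)\big)\big|\\
\le C\jb x^C\big(\eps_n^2\jb{t-t_n}^{-K}+\jb{t-t_{n-1}}^{-K}\big)+C\eps_{n+1}.
\end{multline}
\end{lemma}

\begin{proof}
We omit the index $j$. For $r\in C_c^\infty(\R\setminus\{0\})$ and $\phi=\xi x-\xi^2t$, let
\[
J[r]=J_+^*J_+,\qquad J_+[r]=\begin{pmatrix}1&1_{\xi<0}\,re^{i\phi}\\1_{\xi>0}\,\bar re^{-i\phi}&1\end{pmatrix}.
\]
If $\|r\|_\infty$ is small, the Riemann--Hilbert problem $M_+=M_-J$ on $\R$, with $M(\infty)=I$, is solved by a Neumann series. The function $\mathcal Z[r]=-i\lim_{\xi\to\infty}\xi M_{12}$ solves the NLS equation and is Schwartz in $x$ \cite{BC,FT}. (A scalar conjugation, as below, reduces $J$ to the usual jump matrix.) The series for $\mathcal Z[r]$ consists of $\frac1{2\pi}\int re^{i\phi}d\xi$ and of terms of odd degree at least three. For $r$ supported in a fixed compact set, $\mathcal Z[r]$ and each of its $x$-derivatives are Lipschitz functions of $r\in L^\infty$, uniformly in $(x,t)$.

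Let $r_n$ be the Fourier transform of $\eps_ne^{i\vartheta_n}\widetilde F^n(\cdot,-t_n)$. Put $r=\sum_{n\le n_*}r_n$ and $Z=\mathcal Z[r]$.

Let $G(x)$ be the sum of the absolute values of the inverse Fourier transforms of $1_{\xi>0}r$ and $1_{\xi<0}r$. The Cauchy projections in the Neumann series act on the Fourier side as indicator functions. Hence, at $t=0$, the term of degree $k$ is bounded pointwise by $C^k$ times a convolution of $k$ copies of $G(\pm x)$. An $x$-derivative falls on one of the factors. By the dispersive estimates for a free wave packet,
\[
\|G\|_1\lesssim\sum_n\eps_nt_n^{1/2}=o(1),\qquad\|\jb x^{3/5}G\|_2\lesssim\sum_n\eps_nt_n^{3/5}=o(1),
\]
and the same holds for the differentiated factor. So $Z(0)$ is small in $H^1$, $\jb x^{3/5}Z(0)$ is small in $L^2$, and $Z(0)$ depends continuously on the parameters. The conservation laws and the theorem of Hayashi and Naumkin give \eqref{Zdecay}.

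We turn to \eqref{Zlocal}. Removing the $r_m$ with $m>n$ changes $Z$ by $O(\eps_{n+1})$. Next we remove $r'=\sum_{m<n}r_m$. Put $\tau=t-t_{n-1}$. We may assume that $\tau$ is large and $x\le c\tau$ with a small $c$, since otherwise there is nothing to prove.

By non-stationary phase, each off-diagonal entry of $J_+[r']$ is $O(\tau^{-\infty})$-close in $L^1\cap L^\infty$ to a function $\int_1^\infty h(y)e^{i\xi y}dy$, where $h$ is a Schwartz function supported in $[1,\infty)$. The two entries have disjoint supports, so $J_+[r']$ is a product of two triangular matrices. Hence $J_+[r']=(I+O(\tau^{-\infty}))Y$, where $Y$ is analytic and invertible in the upper half-plane and $Y=I+O(\xi^{-2})$. Also $J_+[r_n+r']=J_+[r_n]J_+[r']$.

Replace $M$ by $MY^{-1}$ in the upper half-plane and by $MY(\bar\xi)^*$ in the lower half-plane. This does not change $\lim\xi M_{12}$, and the new jump is $J[r_n]+O(\tau^{-\infty})$. Thus $\mathcal Z[r_n+r']-\mathcal Z[r_n]=O(\tau^{-\infty})$.

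The same argument shows that $\mathcal Z[r_n]=O(\jb{t-t_n}^{-\infty})$ for $t>t_n$ and $x\le c|t-t_n|$. For $t<t_n$, we first replace $M$ by $M\mathfrak d^{-\sigma_3}$, where the scalar function $\mathfrak d$ solves $\mathfrak d_+=\mathfrak d_-(1+|r_n|^2)^{\operatorname{sgn}\xi}$ and $\mathfrak d(\infty)=1$. The new jump has the same form with the two half-lines interchanged and with $r_n$ multiplied by the smooth unimodular function $\mathfrak d_+\mathfrak d_-$. So the argument applies again. The $x$-derivatives inherit these decay estimates by interpolation.

Finally, $\mathcal Z[r_n]$ differs from its linear part by $O(\eps_n^3)$ everywhere. A geometric mean of this bound and the rapid decay gives \eqref{Zlocal}.
\end{proof}

\section{One collision and one excursion}
\label{sec-stage}

Fix a large constant $K$, then a small constant $\kappa>0$, and then take $T_1$ large. Put $\ell_n=T_n^\kappa$. Let $\chi$ be smooth, with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. Let $u$ be the solution of \eqref{nls} with
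\[
u=e^{i\vartheta_{n_*}}B_0(\ell_{n_*+1})+\chi Z\quad\text{at }t=t_{n_*}+\ell_{n_*+1}.
\]
By the conservation laws, $u$ is bounded in $H^1$ by an absolute constant. So every remainder $\eta$ below satisfies $\|\eta\|_\infty^2\lesssim\|\eta\|_2$.

We follow $u$ backward in time. In this section we fix $n\le n_*$ and assume that
\begin{equation}\label{entry}
\big\|u-\chi Z-e^{i\vartheta_n}B_0(\ell_{n+1})\big\|_2\le T_{n+1}^{-1/8}\quad\text{at }t=t_n+\ell_{n+1}.
\end{equation}
The aim is to recover \eqref{entry} with $n-1$ in place of $n$. We write $T,\eps,\delta,\ell,b,\widetilde F$ for $T_n,\eps_n,\delta_n,\ell_n,b^n,\widetilde F^n$, and $\ell'=\ell_{n+1}$. The notation $g\lessapprox h$ means $|g|\lesssim T^{C\kappa}h$, where $C$ does not depend on $\kappa$. Powers of $\ell$ and of $\log T$ are absorbed in it. We choose $\kappa$ so small that all these losses are below $T^{10^{-4}}$.

\subsection{Step 1: The collision}

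In this step we shift the time and the phase so that $t_n=0$ and $\vartheta_n=0$. Let $W=AF(b)$. On $[-\ell,\ell']$ we write
\[
u=B_0+V+\eta,\qquad V=\chi Z+\eps(W-\chi\widetilde F)\in H^2_\Gamma .
\]

\begin{lemma}\label{lem-collision}
We have $\|\eta(t)\|_2\lesssim\eps^2\jb t^{-K/2}$ on $[0,\ell']$ and $\|\eta(t)\|_2\lessapprox\eps^2$ on $[-\ell,0]$.
\end{lemma}

\begin{proof}
Since $T_{n+1}\ge T^{100}$ and $\kappa$ is small, \eqref{Zlocal} gives
\begin{equation}\label{Zwindow}
|Z-\eps\widetilde F|+|\partial_x(Z-\eps\widetilde F)|\lesssim\eps^2\jb x^C\jb t^{-2K},\qquad|V|\lesssim\eps\jb x^C\jb t^{-2K}.
\end{equation}
The residual of $B_0+V$ in \eqref{nls} is
\[
R=[\Delta,\chi](Z-\eps\widetilde F)+f'(B_0)\chi(Z-\eps\widetilde F)+f_2(V,V)+f(V)-\chi f(Z).
\]
Recall that $W-\chi\widetilde F$ is a Schwartz function. Thus every term of $R$ contains a factor that decays rapidly in $x$, and $\|R\|_2\lesssim\eps^2\jb t^{-K}$. The remainder satisfies
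\[
|i\eta_t+L\eta+R|\lesssim\big(|B_0||V|+|V|^2+|\eta|\big)|\eta| .
\]
We estimate $P_c\eta$ by \eqref{strichartz}. We estimate $P_d\eta$ by integrating $\frac d{dt}\omega(\eta,\psi)=\jb{i\eta_t+L\eta,\psi}$ for tangent vectors $\psi=O(\jb t^Ce^{-x/2})$. In the latter estimate, $|V|^2$ is controlled by \eqref{Zwindow}.

Assume that $\|\eta\|_2\le\eps^{3/2}\jb{\cdot}^{-K/2}$ on $[t,\ell']$, where $t\ge0$. Then \eqref{entry} and \eqref{Zdecay} give
\[
\|\eta(t)\|_2\lesssim\eps^2\jb t^{C-3K/4}+o(1)\int_t^{\ell'}\jb{t'}^{-1}\|\eta(t')\|_2\,dt',
\]
where $C$ does not depend on $K$. Gronwall's inequality improves the assumption and proves the first bound. On $[-\ell,0]$ we argue in the same way, starting from $\|\eta\|_2\le\eps^{3/2}$. There all powers of $\jb t$ are $\lessapprox1$.
\end{proof}

The next lemma computes the effect of the pulse on the solitons.

\begin{lemma}\label{lem-kick}
Let $\rho=u-\chi Z-B_0$ at $t=-\ell$. Then $\|\rho\|_2\lessapprox\eps^2$ and, for $d\in\R^N_0$ and $i=1,2$,
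\begin{gather*}
\omega(\rho,d\psi^i)-\eps^2\sum_jw_jd_j\cQ_i(F_j(b))\lessapprox\eps^3|d|,\\
\omega(\rho,iB_0)\lessapprox\eps^3,\qquad \omega(\rho,\psi^0)-\eps^3\cC(F(b))\lessapprox\eps^4 .
\end{gather*}
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{lem-collision}. Put $U=u-B_0=\eps W+U_2$. By Lemma \ref{lem-collision} and \eqref{Zwindow}, $\|e^{-x/8}U_2\|_2$ obeys the same bounds as $\|\eta\|_2$. If $i\psi_t+L\psi=G$ on $\Gamma$, then
\begin{equation}\label{identity}
-\frac d{dt}\omega(U,\psi)=\jb{f_2(U,U)+f(U),\psi}+\jb{U,G}.
\end{equation}
We integrate over $[-\ell,\ell']$. For all test functions used below, the term at $\ell'$ is $O(\eps^4)$ by \eqref{entry}. At $-\ell$ we may replace $U$ by $\rho$, by \eqref{Zlocal}. The test function $d\psi^i$, for which $G=0$, gives the first estimate.

Now let $\mathcal D=i$ or $\mathcal D=\partial_t-i$. Put $\psi=\mathcal DB_0$ and $\psi'=\mathcal DW-A\mathcal DF(b)$. Then $\psi'$ is a Schwartz function of $(x,t)$ with values in $H^2_\Gamma$. Since $\mathcal D$ generates a symmetry of \eqref{nls},
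\[
i\psi'_t+L\psi'=-2f_2(W,\psi).
\]
The trilinear form $\jb{f_2(g,h),k}$ is symmetric. Hence $\frac d{dt}\omega(W,\psi')=2\jb{f_2(W,W),\psi}$, and so
\begin{equation}\label{cancel}
\int_\R\jb{f_2(W,W),\psi}\,dt=0 .
\end{equation}
Apply \eqref{identity} to $\psi+\eps\psi'$. The terms of order $\eps$ that are linear in $U_2$ cancel, because
\[
\jb{f_2(U,U),\psi}-2\eps\jb{f_2(W,U),\psi}=\jb{f_2(U_2,U_2),\psi}-\eps^2\jb{f_2(W,W),\psi}.
\]
By \eqref{cancel}, we obtain
\[
\omega(\rho,\psi)-\eps^3\int_\R\big(\jb{f(W),\psi}+\jb{f_2(W,W),\psi'}\big)dt\lessapprox\eps^4 .
\]
For $\mathcal D=\partial_t-i$ we have $\psi'=W^\flat$, and the integral is $\cC(F(b))$.
\end{proof}

\subsection{Step 2: Modulation during the excursion}

From now on let $n\ge2$, and shift the time and the phase so that $t_{n-1}=0$ and $\vartheta_{n-1}=0$. We work on $[\ell,T-\ell]$ and put $\tau=\min(t,T-t)$. By \eqref{Zlocal},
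\begin{equation}\label{Zouter}
|Z|+|Z_x|\lesssim\jb x^CT^{-20}\quad\text{on this interval.}
\end{equation}
The breather $B_\delta$ has the parameters
\[
p_*(t)=\big(1,\ (1+\delta^2)t,\ \log(\delta^{-1}\sin2\delta t),\ \delta\cot2\delta t\big).
\]

We allow different two-solitons on different edges. Let $\bp=(p_1,\dots,p_N)$, where
\[
p_j=p^R+ip^I_j,\qquad p^R,p_j^I\in\R^4,\qquad\sum_jw_jp_j^I=0 .
\]
These $\bp$ form a real vector space of dimension $4N$. Define $\Phi(\bp)\in H^2_\Gamma$ by
\[
\Phi_j=q(x;p_j)-(1-\chi(x))\Big[q(0;p_j)-q(0;p^R)+x\sum_lw_l\,q_x(0;p_l)\Big].
\]
Since $q(0;p)$ is even and $q_x(0;p)$ is odd in $\im p$, the bracket vanishes to second order at $p^I=0$. All its derivatives are $O(1/\tau)$ by Lemma \ref{lem-outer}. Put $d_j=p_j-p_*$ and
\[
\zeta=\max_j\Big(\tau|d_j^s|+\tau|d^\mu_j|+|d_j^\theta|+|d^y_j|\Big).
\]

By Lemma \ref{lem-outer}, $\Phi$ is close to a collection of $N$ single solitons, and $\bp$ is a system of coordinates for their $4N$ real parameters. The solitons are located near $x=\log\tau$. Hence the matrix $\omega(\partial_a\Phi,\partial_{a'}\Phi)$ has an inverse bounded by a power of $\log T$. By the implicit function theorem, we can write
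\begin{equation}\label{decomp}
u=\Phi(\bp)+\chi Z+\eta,\qquad\omega(\eta,\partial_a\Phi(\bp))=0\quad(1\le a\le4N),
\end{equation}
as long as $\zeta+\|\eta\|_2\le T^{-1/10}$. The decomposition is $C^1$ in time and continuous in $u$. Let
\[
\bX(\bp)_j=X(p^R)+iDX(p^R)p^I_j,\qquad\Theta=|\dot\bp-\bX(\bp)|+\zeta^2\tau^{-2}.
\]

\begin{lemma}\label{lem-mod}
Let $I=[t,t']\subset[\ell,T-\ell]$. Assume that $\zeta+\|\eta\|_2\le T^{-1/10}$ on $I$ and that $\|\zeta\|_{L^2(I)}+\|\eta\|_{L^1(I;L^\infty)}\le T^{-1/10}$. Then on $I$
\begin{gather}
\Theta\lessapprox\zeta^2\tau^{-2}+\|\eta\|_\infty^2+T^{-10},\label{force}\\
\|\eta\|_{\mathcal S(I)}\lessapprox\|\eta(t')\|_2+\|\zeta^2/\tau\|_{L^{4/3}(I)}+\|\Theta\|_{L^1(I)}+T^{-9}.\label{rad}
\end{gather}
\end{lemma}

\begin{proof}
Let $\mathcal E(\bp)=iD\Phi\,\bX+\Delta\Phi+f(\Phi)$. By \eqref{X}, the difference $\bX(\bp)_j-X(p_j)$ is $O(\zeta^2/\tau^2)$, and its derivative in $\bp$ is $O(\zeta/\tau)$. Each $q(\cdot\,;p_j)$ solves the equation along the flow of $X$. Hence $\mathcal E$ is the sum of a term $O(\zeta^2/\tau)$ supported in $x\le1$ and a term with $L^2$ norm $\lessapprox\zeta^2/\tau^2$. Also $\|\partial_a\mathcal E\|_1\lessapprox\zeta/\tau$.

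By \eqref{Zouter}, the remainder solves
\begin{equation}\label{etaeq}
i\eta_t+\Delta\eta+f'(\Phi)\eta=-\mathcal E-iD\Phi(\dot\bp-\bX)-\mathcal N,
\end{equation}
where $\mathcal N=O(|\eta|^2+|Z|^2|\eta|)+O_{L^2}(T^{-10})$. Differentiating the definition of $\mathcal E$ gives
\[
(\Delta+f'(\Phi))\partial_a\Phi+iD\partial_a\Phi\,\bX=\partial_a\mathcal E-iD\Phi\,\partial_a\bX .
\]
The last term is orthogonal to $\eta$. Therefore the time derivative of the constraints in \eqref{decomp} reads
\[
\omega\big(D\Phi(\dot\bp-\bX),\partial_a\Phi\big)=-\jb{\eta,\partial_a\mathcal E}-\jb{\mathcal E+\mathcal N,\partial_a\Phi}+\omega\big(\eta,D\partial_a\Phi(\dot\bp-\bX)\big).
\]
Since $\partial_a\Phi=O(1/\tau)$ for $x\le1$, this proves \eqref{force}.

The vectors $\partial_a\Phi$ at $p_*$ span the space $\mathcal T_t$ of $B_\delta$. So the constraints give $\|P_d\eta\|_r\lessapprox\zeta\|\eta\|_r$ for $r=2,\infty$. For $P_c\eta$ we apply \eqref{strichartz} to \eqref{etaeq}. We have
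\begin{gather*}
\|(f'(\Phi)-f'(B_\delta))\eta\|_{L^{4/3}L^1}\lessapprox\|\zeta\|_{L^2}\|\eta\|_{\mathcal S},\\
\|\eta^2\|_{L^1L^2}\le\|\eta\|_{L^1L^\infty}\|\eta\|_{\mathcal S},
\end{gather*}
and both terms can be absorbed. The term $|Z|^2|\eta|$ is handled by Gronwall's inequality. By \eqref{Zdecay}, it costs a factor $T^{o(1)}\le T^\kappa$. This proves \eqref{rad}.
\end{proof}

Next we solve the linearization of \eqref{X} at $p_*$. Near $p_*$, the solutions of \eqref{X} are given by
\[
e^y=E^{-1/2}\sin\big(2E^{1/2}(st+c)\big),\qquad\theta=(s^2+E)t+\theta_0 .
\]
Their derivatives in $(E,s,\theta_0,c)$ at $p_*$ form a fundamental system, which we use for $t\le T/2$. For $t\ge T/2$ we use the analogous system in which $st+c$ is replaced by $s(T-t)-c$ in the first formula, and $t$ by $t-T$ in the second. Let $\lambda_j^E,\lambda_j^s,\lambda_j^\theta,\lambda_j^c$ be the coefficients of $d_j$ in this system. In particular, $\lambda^E_j=DE(p_*)d_j$ and $\lambda^s_j=d_j^s$. We drop the index $j$ when taking maxima.

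Differentiation of the explicit solution gives
\begin{equation}\label{zeta}
\zeta\lesssim\tau^2|\lambda^E|+\tau|\lambda^s|+|\lambda^\theta|+\tau^{-1}|\lambda^c| .
\end{equation}
Conversely, for $t\le T/2$ we have $st+c=e^yh(\mu e^y)$, where $h(\beta)=\arccos\beta/(2\sqrt{1-\beta^2})$ is smooth near $[0,1]$. Hence the linear functionals $\lambda^E,\lambda^s,\lambda^\theta,\lambda^c$ have norms $O(\tau^{-1})$, $O(1)$, $O(\tau)$, $O(\tau^2)$. The same holds for $t\ge T/2$ by symmetry. Since $\dot d_j-DX(p_*)d_j=O(\Theta)$, we get
\begin{equation}\label{lambda}
\tau|\dot\lambda^E|+|\dot\lambda^s|+\tau^{-1}|\dot\lambda^\theta|+\tau^{-2}|\dot\lambda^c|\lesssim\Theta .
\end{equation}
When we change the system at $t=T/2$, the coefficients $\lambda^E,\lambda^s$ do not change, and $\lambda^\theta,\lambda^c$ change by $O(T|\lambda^s|+T^3|\lambda^E|)$.

The following lemma gives the data at the start of the backward excursion. Note that $\re\lambda^E_j$ does not depend on $j$ and that $(\im\lambda^E_j)_j\in\R^N_0$.

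\begin{lemma}\label{lem-start}
At $t=T-\ell$, the decomposition \eqref{decomp} exists, and
\begin{gather*}
\max_j|d_j|+\|\eta\|_2\lessapprox T^{-4/3},\qquad|\lambda^s|\lessapprox|\lambda^E|+T^{-2},\\
\re\lambda^E_j-\frac{\pi^2}8b_0T^{-2}\lessapprox T^{-8/3},\qquad\im\lambda_j^E-T^{-4/3}c(b)b_j\lessapprox T^{-2}\quad(j<N).
\end{gather*}
\end{lemma}

\begin{proof}
By the choice of $\vartheta_n$, we have $e^{i\vartheta_n}B_0(-\ell)=q(\cdot\,;p_0)$, where $p_0$ is real, $E(p_0)=0$, and $p_0-p_*(T-\ell)\lessapprox T^{-2}$. The first estimate follows from Lemma \ref{lem-kick}, since $\eps^2=T^{-4/3}$.

Let $\dot s_j,\dot E_j$ be the variations of $s,E$ at $p_0$ in the direction $p_j-p_0$. The constraints in \eqref{decomp} show that $\rho$ and $D\Phi(p_0)(\bp-p_0)$ have the same pairings with tangent vectors, up to errors $\lessapprox\eps^4$. By \eqref{pairing} and Lemmas \ref{lem-pulses} and \ref{lem-kick},
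\begin{gather*}
\re\dot s_j\lessapprox\eps^3,\qquad\re\dot E_j-\tfrac{\pi^2}4\big(1+\tfrac{b_0}2\big)\eps^3\lessapprox\eps^4,\\
\im(2\dot s_j+\dot E_j)-2\eps^2\cQ_1^\circ(F(b))_j\lessapprox\eps^3,\qquad\im(2\dot s_j-\dot E_j)\lessapprox\eps^3 .
\end{gather*}
It remains to use $\lambda_j^s=\dot s_j$, $\lambda^E_j-\dot E_j+\delta^2\lessapprox\eps^4$, and $\delta^2=\frac{\pi^2}4\eps^3$.
\end{proof}

\subsection{Step 3: Return to the previous collision}

The solitons reach the vertex again at the right time if their binding energies have the right values in the middle of the excursion.

\begin{lemma}\label{lem-return}
Assume that $|\lambda^E(T-\ell)|\le T^{-2.65}$. Then \eqref{decomp} persists on $[T/2,T-\ell]$, and
\begin{equation}\label{drift}
|\lambda^E(T/2)-\lambda^E(T-\ell)|\le T^{-2.66}.
\end{equation}
If in addition $\lambda^E(T/2)=0$, then \eqref{decomp} persists on $[\ell,T-\ell]$ with
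\begin{equation}\label{final}
\zeta\le T^{-0.15},\qquad\|\eta\|_2\le T^{-1.332}+T^{-0.29}\tau^{-2},
\end{equation}
and \eqref{entry} holds with $n-1$ in place of $n$.
\end{lemma}

\begin{proof}
We use two continuity arguments, both backward in time. We write $\int_{\sim\tau}$ for the integral over a dyadic time interval at distance about $\tau$ from the nearest collision.

On $[T/2,T-\ell]$, assume that
\[
\zeta\le\tau T^{-1.64}+T^{-1.332},\qquad\|\eta\|_{\mathcal S}\le T^{-1.332}.
\]
Then Lemma \ref{lem-mod} applies. By \eqref{force} and H\"older's inequality,
\[
\int_{\sim\tau}\Theta\lessapprox\tau T^{-3.28}+\tau^{1/2}T^{-2.664}\lesssim\tau^{1/2}T^{-2.664}.
\]
Together with \eqref{lambda} and Lemma \ref{lem-start}, this gives \eqref{drift} and
\begin{equation}\label{half}
|\lambda^E|\lesssim T^{-2.65},\qquad|\lambda^s|\lessapprox T^{-2},\qquad|\lambda^\theta|+\tau^{-1}|\lambda^c|\lessapprox T^{-4/3}+\tau T^{-2.164}.
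\end{equation}
By \eqref{zeta}, $\zeta\lessapprox\tau T^{-1.65}+T^{-4/3}$. Since $\|\zeta^2/\tau\|_{L^{4/3}}\lesssim T^{-1.53}$, the estimate \eqref{rad} gives $\|\eta\|_{\mathcal S}\lessapprox T^{-4/3}$. Both assumptions are improved.

Now let $\lambda^E(T/2)=0$. After the change of system, \eqref{half} gives at $t=T/2$
\[
|\lambda^s|\lessapprox T^{-2},\qquad|\lambda^\theta|\lessapprox T^{-1},\qquad|\lambda^c|\lessapprox T^{-0.164}.
\]
On $[\ell,T/2]$, where $\tau=t$, assume that
\[
\zeta\le T^{-0.99}+T^{-0.15}\tau^{-1},\qquad\|\eta\|_{\mathcal S[t,T/2]}\le T^{-1.332}+T^{-0.29}\tau^{-2}.
\]
Summation over dyadic intervals shows that Lemma \ref{lem-mod} applies again. We obtain
\[
\int_{\sim\tau}\Theta\lessapprox\tau^{1/2}T^{-2.664}+T^{-1.98}\tau^{-1}+T^{-0.3}\tau^{-3}.
\]
Hence $\int_t^{T/2}t'^2\,\Theta(t')\,dt'\lessapprox T^{-0.164}$. By \eqref{zeta}, \eqref{lambda} and \eqref{rad},
\[
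\zeta\lessapprox T^{-1}+T^{-0.164}\tau^{-1},\qquad\|\eta\|_{\mathcal S[t,T/2]}\lessapprox T^{-4/3}+T^{-0.3}\tau^{-9/4}.
\]
Again both assumptions are improved, and \eqref{final} follows. Finally, $\|B_\delta(\ell)-B_0(\ell)\|_2\lessapprox T^{-2}$. So at $t=\ell$ we have $\|u-\chi Z-B_0\|_2\lessapprox T^{-0.15}$, which gives \eqref{entry} for $n-1$.
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{sec-proof}

\subsection{Step 1: Choice of the parameters}

Fix $n_*$ and $b^1=0$. Let $\mathcal A_{n_*}$ be the cube of all $(b^2,\dots,b^{n_*})$. Condition \eqref{entry} holds on it for $n=n_*$, by the definition of $u$.

Suppose that $n\ge2$ and that $\mathcal A_n$ is a closed subset of the cube on which \eqref{entry} holds. Let $Y_n\in\R^N$ and $Y_n'\in\R^N$ be the values of
\[
\big(\re\lambda^E_1,\ \im\lambda^E_1,\dots,\im\lambda^E_{N-1}\big)
\]
at the times $T-\ell$ and $T/2$ of Section \ref{sec-stage}. Fix a continuous function $h$ with values in $[0,1]$ such that $h=1$ on $[0,\frac12]$ and $h=0$ on $[1,\infty)$. Define
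\[
G_n=Y_n+h\big(T^{2.65}|\lambda^E(T-\ell)|\big)\,(Y_n'-Y_n).
\]
By Lemma \ref{lem-return}, $G_n$ is well defined and continuous on $\mathcal A_n$, and $G_n-Y_n=O(T^{-2.66})$. If $G_n=0$, then $Y_n=O(T^{-2.66})$, so the cutoff equals $1$ and $Y_n'=0$. Hence \eqref{entry} holds for $n-1$ on the closed set
\[
\mathcal A_{n-1}=\mathcal A_n\cap\{G_n=0\}.
\]

By Lemma \ref{lem-start}, the $i$-th component of $G_n$ has the sign of $b^n_i$ at the points of $\mathcal A_n$ where $b_i^n=\pm1$, for $0\le i<N$. By Tietze's theorem, this component extends continuously to the whole cube so that it is nonnegative on the face $b_i^n=1$ and nonpositive on the face $b^n_i=-1$. The Poincar\'e--Miranda theorem gives a common zero of all the extended components, for $2\le n\le n_*$. By descending induction on $n$, this zero lies in every $\mathcal A_n$.

Let $u^{n_*}$ be the corresponding solution. The estimates of Section \ref{sec-stage} hold for it on the whole interval $[t_1,t_{n_*}]$.

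\subsection{Step 2: Passage to the limit}

The solutions $u^{n_*}$ are bounded in $L^\infty(\R,H^1_\Gamma)$, and their time derivatives are bounded in the dual space. A subsequence converges, locally uniformly in $(x,t)$ and weakly in $H^1_\Gamma$ for each $t$, to a solution $u$ of \eqref{nls}. By uniqueness, $u\in C(\R,H^1_\Gamma)$.

We combine \eqref{Zdecay}, Lemma \ref{lem-collision}, \eqref{final} and the bound $\|\eta\|^2_\infty\lesssim\|\eta\|_2$. Within time $\ell_n$ of $t_{n-1}$ or $t_n$, we also use that $B_{\delta_n}-B_0\lessapprox T_n^{-2}$. It follows that the supremum in \eqref{shadow}, computed for $u^{n_*}$, is at most $CT_{n-1}^{-1/20}$ for $2\le n\le n_*$. This bound passes to the limit and proves \eqref{shadow}.

By Lemma \ref{lem-collision} and \eqref{Zdecay}, $u^{n_*}(t_1)=B_0(0)+o(1)$ in $L^2$, and hence in $L^4$. The energy of $u^{n_*}$ equals that of $B_0$ up to $o(1)$. Therefore $u^{n_*}(t_1)=B_0(0)+o(1)$ in $H^1$, and the same is true of the weak limit $u(t_1)$.

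\subsection{Step 3: Decay of the initial datum}

In this step constants may depend on $t_1$. Let $v=u^{n_*}-\chi Z$. At each time in $[t_1,t_{n_*}]$, the function $v$ is the sum of a remainder $\eta$ and of a profile, which is $B_0+\eps(W-\chi\widetilde F)$ or $\Phi(\bp)$ up to a phase. By Lemma \ref{lem-collision}, \eqref{final} and the lacunarity of the gaps,
\[
\|\eta(t)\|_\infty^2\lesssim\|\eta(t)\|_2\lesssim t^{-1.33}.
\]

Let $R$ be large, $\chi_R(x)=\chi(x/R)$ and $t_R=R^{0.43}$. For $t\le t_R$, the profile is $O(R^{-10})$ in $L^2\cap L^\infty$ on $\{x>R/2\}$. In this region $iv_t+v_{xx}+f(Z+v)-f(Z)=0$. Since $v$ is bounded in $H^1$,
\[
\Big|\frac d{dt}\|\chi_Rv\|_2\Big|\le\frac CR+C\big(\|Z\|_\infty^2+t^{-1.33}\big)\|\chi_Rv\|_2 .
\]
If $n_*$ is so large that $t_{n_*}\ge t_R$, then Gronwall's inequality and \eqref{Zdecay} give
\[
\|\chi_Rv(t_1)\|_2\lesssim t_R^{0.005}\big(t_R^{-1.33}+t_R/R\big)\lesssim R^{-0.56}.
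\]
For $0\le s\le1$, the flow on $H^1$ preserves the property $\jb x^su\in L^2$, with bounds on bounded time intervals. So \eqref{Zdecay} gives $\|\chi_RZ(t_1)\|_2\lesssim R^{-3/5}$. In the limit $n_*\to\infty$ we obtain $\|\chi_Ru(t_1)\|_2\lesssim R^{-0.56}$ for all large $R$. Hence $\jb x^{11/20}u(t_1)\in L^2$, and the same holds at $t=0$. The proof of Theorem \ref{main} is complete.

\section{Conclusion}
\label{sec-conclusion}

We have shown that solitons of the cubic NLS equation on a star graph without a dominant edge can leave the vertex and return to it infinitely many times. The equation is integrable on each edge and in the symmetric sector, but the vertex lets radiation change the eigenvalues of a breather. As a consequence, soliton resolution fails for some integrable data of finite energy arbitrarily close to the double-pole solution.

Three questions remain open. The proof does not cover graphs with $w_j\ge\frac12$ for some $j$, which include the balanced graphs with one incoming edge studied in \cite{KPG}. On those graphs the asymmetry in Lemma \ref{lem-pulses} cannot be cancelled by our packets, in agreement with the monotonicity of the momentum. Next, the $n$-th pulse starts at a distance of order $T_n$ with norm $T_n^{-2/3}$, so our data decay slowly. We do not know whether recurrent collisions occur for data of finite variance. Finally, it is not known whether resolution holds for generic data on the standard Kirchhoff graph.

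\end{document}
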